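\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2.6cm,right=2.6cm,top=3cm,bottom=3cm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\newtheorem{Rem}[Def]{Remark}
\theoremstyle{plain}
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Lem}[Def]{Lemma}
\newtheorem{Pro}[Def]{Proposition}
\newtheorem{Cor}[Def]{Corollary}
\newtheorem{Que}[Def]{Question}
\numberwithin{equation}{section}

\newcommand{\IN}{\mathbb N}\newcommand{\IR}{\mathbb R}\newcommand{\IC}{\mathbb C}
\newcommand{\IZ}{\mathbb Z}\newcommand{\IS}{\mathbb S}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}\newcommand{\cJ}{\mathcal J}\newcommand{\cK}{\mathcal K}
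\newcommand{\cP}{\mathcal P}\newcommand{\cQ}{\mathcal Q}
\newcommand{\ox}{\otimes}\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\osc}{osc}

\title{$K$-theory of ghostly ideals for spaces without expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{19K56, 46L80, 47L20, 51F30}
\keywords{Roe algebra, ghostly ideal, $K$-theory, expander, coarse groupoid}

\begin{document}

\begin{abstract}
Let $X$ be a metric space with bounded geometry. We prove that the inclusions of the geometric ideals of its Roe algebra into the corresponding ghostly ideals are all $K$-theory isomorphisms if and only if $X$ contains no expanders. Guo, Li and Wang had obtained these isomorphisms for spaces that coarsely embed into an $L^p$-space. In the absence of expanders we prove more. Every closed ideal of the Roe algebra, or of the uniform Roe algebra, has the same $K$-theory as the closure of its finite propagation elements. Moreover, the maximal and reduced crossed products by the coarse groupoid have the same $K$-theory for all coefficients.
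\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a metric space with bounded geometry. In Yu's terminology, an element of the Roe algebra $C^*(X)$ is a \emph{ghost} if its matrix entries tend to zero at infinity. The ghosts form a closed ideal $\cG$ containing the ideal $\cK$ of compact operators, and Roe and Willett \cite{RW} showed that $\cG=\cK$ exactly when $X$ has Property A. For index theory, the question is whether $K$-theory sees the difference between the two ideals. It does for a coarse disjoint union of expander graphs. There the projection onto the functions that are constant on each graph gives a class in $K_0(\cG)$ which does not come from $K_0(\cK)$. Such classes are behind the counterexamples to the coarse Baum--Connes conjecture in \cite{HLS}.

The pair $\cK\subseteq\cG$ is the case $U=X$ of a family of pairs $\cI(X,U)\subseteq\cG(X,U)$, the \emph{geometric} and \emph{ghostly} ideals of an invariant open set $U\subseteq\beta X$. For spaces that coarsely embed into Hilbert space, Finn-Sell \cite{FS} proved that $\cK\to\cG$ is a $K$-theory isomorphism. This was extended to every $U$ by Wang and Zhang \cite{WZ} for uniform Roe algebras, and by Wang, Fu and Zhang \cite{WFZ} for Roe algebras. Both extensions use Tu's theorem \cite{Tu} that a-T-menable groupoids are $K$-amenable. The most general result known to us is that of Guo, Li and Wang \cite[Theorem 1.1]{GLW}. Using the Bott--Dirac operators of \cite{WXYZ}, they proved that $K_*(\cI(X,U))\cong K_*(\cG(X,U))$ for all $U$ if $X$ coarsely embeds into an $L^p$-space with $1\le p<\infty$.

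In this paper we find the exact hypothesis for this theorem, and we extend its conclusion to all ideals. We say that $X$ \emph{contains expanders} if, for some $R$, the graph obtained by joining the points of $X$ at distance at most $R$ has a sequence of expander graphs among its subgraphs (Definition \ref{def:expander}). For a closed ideal $\cJ$, we write $\cJ^\circ$ for the closure of the set of finite propagation elements of $\cJ$. For example, $\cG(X,U)^\circ=\cI(X,U)$.

\begin{Thm}[Theorem \ref{thm:main} and Section \ref{sec:converse}]\label{thm:intro}
For a metric space $X$ with bounded geometry, the following are equivalent.
\begin{itemize}
\item[(1)] $X$ contains no expanders.
\item[(2)] For every closed ideal $\cJ$ of $C^*(X)$, the inclusion induces an isomorphism $K_*(\cJ^\circ)\to K_*(\cJ)$.
\item[(3)] For every invariant open set $U\subseteq\beta X$, the inclusion induces an isomorphism
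\[
i_*:K_*(\cI(X,U))\to K_*(\cG(X,U)).
\]
\item[(4)] The map $i_*:K_0(\cK)\to K_0(\cG)$ is split injective.
\item[(5)] For every closed ideal $\cJ$ of the uniform Roe algebra $C^*_u(X)$, the inclusion induces an isomorphism $K_*(\cJ^\circ)\to K_*(\cJ)$.
\end{itemize}
\end{Thm}

A space that coarsely embeds into an $L^p$-space contains no expanders, and the converse fails by the examples of Arzhantseva and Tessera \cite{AT}; see Remark \ref{rem:Lp}. So (1)$\Rightarrow$(3) strictly extends the theorem of Guo, Li and Wang. By (4)$\Rightarrow$(1), the hypothesis cannot be weakened, even for the single pair $\cK\subseteq\cG$. Statement (2) covers every ideal between $\cI(X,U)$ and $\cG(X,U)$. It also covers the ideals of non-maximal rank distribution, which are set aside in \cite{GLW}. As far as we know, (2) and (5) are new even for spaces that coarsely embed into Hilbert space.

The proof constructs a $K$-theoretic substitute for Property A, which we call a \emph{virtual line} (Definition \ref{def:line}). Roughly, it is a slowly varying family of localized virtual vector spaces of dimension one. The whole family lives in one finite-dimensional Hilbert space. This is what allows us to treat all ideals: tensoring with a fixed matrix algebra respects every ideal, whereas the construction in \cite{GLW} uses dimensions that grow along $X$. There are three stages.

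\emph{1. From finite sets to means.} We show that a space without expanders has no diffuse expanding measure on $\beta X$ either (Proposition \ref{pro:atom}). By compactness, finitely many subsets of $X$ then witness the absence of expanders at a given scale. The main new tool is a fixed point argument, which produces one set that is almost optimal for many measures at once (Lemma \ref{lem:common}). We combine it with Hume's description of graphs without expanders \cite{Hume}, and with the smoothing of a minimal almost invariant set by a random walk, an idea taken from Kun \cite{Kun}. Expansion with respect to measures on finite subsets was related to ghost projections in \cite{LSZ}.

\emph{2. Bott projections without an embedding.} Convex duality gives a field of inner products on a finite-dimensional space, and from it a slowly varying family of self-maps of a sphere of degree one. This duality with Poincar\'e inequalities is of the kind used by Tessera \cite{Tes}. The use of degree one maps comes from Property (H) of Kasparov and Yu \cite{KY}. For recent work on such maps see \cite{CWZ}, and see \cite{BGL} for the fact that expanders obstruct them.

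\emph{3. Passage to matrices.} Almost commuting matrices replace the Dirac operator. A stacking argument in the spirit of \cite[Proposition 12.6.3]{WY} then turns a homotopy of projections into a slowly varying partial isometry.

The method has two further consequences. The first allows expanders in the part of $X$ described by $U$; see Definition \ref{def:away}.

\begin{Cor}[Corollary \ref{cor:local}]\label{cor:introlocal}
Let $U\subseteq\beta X$ be a non-empty invariant open set. If $X$ has no expanders away from $U$, then $K_*(\cI(X,U'))\to K_*(\cG(X,U'))$ is an isomorphism for every invariant open set $U'\supseteq U$. The converse holds when $U$ is $\sigma$-compact.
\end{Cor}

The second concerns the coarse groupoid $G(X)$ of \cite{STY}. Guo, Li and Wang ask whether $G(X)$ is $K$-amenable when $X$ coarsely embeds into $\ell^p$ \cite[Question 1.5]{GLW}. We obtain the isomorphisms of $K$-groups that a positive answer predicts.

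\begin{Cor}[Corollary \ref{cor:crossed}]\label{cor:introcrossed}
If $X$ contains no expanders, then for every $G(X)$-$C^*$-algebra $\cB$ the quotient map induces an isomorphism
\[
K_*(\cB\rtimes_{\max}G(X))\to K_*(\cB\rtimes_rG(X)).
\]
\end{Cor}

We do not settle the following two points.

\begin{Que}
Can Corollary \ref{cor:introcrossed} be lifted to $K$-amenability in the sense of equivariant $KK$-theory? Is $\sigma$-compactness needed in Corollary \ref{cor:introlocal}?
\end{Que}

Section \ref{sec:prelim} contains the definitions and reduces the main theorem to the existence of virtual lines. Section \ref{sec:construction} constructs them in four steps. Section \ref{sec:applications} proves the converse statements and the corollaries.

\section{Expanders and ideals in Roe algebras}\label{sec:prelim}

In this section $(X,d)$ is a non-empty metric space with bounded geometry. Thus $N_R=\sup_x\#B(x,R)$ is finite for every $R$, where $B(x,R)$ is the closed ball. We put $B(Y,R)=\bigcup_{y\in Y}B(y,R)$. Two sets $Y,Z$ are \emph{$R$-apart} if $d(y,z)>R$ for all $y\in Y$ and $z\in Z$.

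\subsection{Expanders in a metric space}

For disjoint sets $B,B'$ of vertices of a graph, let $e(B,B')$ be the number of edges between them.

\begin{Def}\label{def:expander}
Let $h>0$. A finite non-empty set $A$ of vertices of a graph is an \emph{$h$-expander} if
\[
e(B,A\setminus B)\ge h\min\{\#B,\#(A\setminus B)\}\qquad\text{for all }B\subseteq A.
\]
The \emph{$R$-graph} of $X$ joins distinct points at distance at most $R$. Its $h$-expanders are called \emph{$(R,h)$-expanders}. The space $X$ \emph{contains expanders} if, for some $R,h>0$, it has $(R,h)$-expanders of arbitrarily large cardinality.
\end{Def}

\begin{Rem}\label{rem:Lp}
Let $A$ be an $(R,h)$-expander, and let $f:A\to L^p$ send the ends of each edge to points at distance at most $1$. By Matou\v sek's inequality \cite{Mat}, the average of $\|f(x)-f(y)\|$ over $A\times A$ is bounded in terms of $N_R$, $h$ and $p$. For a coarse embedding $f$ of $X$, bounded geometry forces this average to tend to infinity with $\#A$. So a space that coarsely embeds into an $L^p$-space contains no expanders. On the other hand, \cite{AT} constructs box spaces that admit no weakly embedded expander, and hence contain no expanders, but coarsely embed into no $L^p$-space with $1\le p<\infty$.
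\end{Rem}

The following pruning argument is standard.

\begin{Lem}\label{lem:prune}
If $X$ has arbitrarily large $(R,h)$-expanders, then the complement of any finite set $F$ contains arbitrarily large $(R,h/8)$-expanders.
\end{Lem}

\begin{proof}
Take an $(R,h)$-expander $A$ so large that $\#F<\#A/4$ and $N_R\#F\le h\#A/8$. Start with $A'=A\setminus F$. As long as $\#A'>\frac34\#A$ and $A'$ is not an $(R,h/8)$-expander, remove from $A'$ the smaller side of a cut that violates the defining inequality. If the process ended with $\#A'\le\frac34\#A$, we would have $\#A'>\frac38\#A$ and
\[
e(A',A\setminus A')<\tfrac h8\#A+N_R\#F\le\tfrac h4\#A.
\]
This contradicts the expansion of $A$. So the process ends with an $(R,h/8)$-expander having more than $\frac34\#A$ points.
\end{proof}

\subsection{Ideals and their geometric parts}

Let $\cH$ be a separable infinite-dimensional Hilbert space. Let $\IC[X]$ be the algebra of bounded operators $T=(T_{xy})$ on $\ell^2(X)\ox\cH$ whose entries are compact and vanish when $d(x,y)$ exceeds some constant. Its closure is the \emph{Roe algebra} $C^*(X)$. Taking $\cH=\IC$ instead gives the \emph{uniform Roe algebra} $C^*_u(X)$.

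Let $U\subseteq\beta X$ be open. Call $Y\subseteq X$ \emph{$U$-small} if $\overline Y\subseteq U$. Invariance of $U$ under $G(X)$ means that $B(Y,R)$ is $U$-small whenever $Y$ is. If $U$ is invariant and non-empty, then finite sets are $U$-small.

\begin{Def}[\cite{WZ,WFZ,GLW}]
Let $U\subseteq\beta X$ be invariant and open. The \emph{ghostly ideal} $\cG(X,U)$ consists of those $T\in C^*(X)$ for which the set $\{x:\|T_{xy}\|\ge\eps\text{ for some }y\}$ is $U$-small for each $\eps>0$. The \emph{geometric ideal} $\cI(X,U)$ is the closure of $\cG(X,U)\cap\IC[X]$.
\end{Def}

An operator of propagation at most $R$ has norm at most $N_R\sup\|T_{xy}\|$. It follows that $\cI(X,U)$ is the closure of the union of the algebras $\chi_Y\IC[X]\chi_Y$ over all $U$-small $Y$. The same definitions and remarks apply to $C^*_u(X)$.

Our argument uses only the following structure.

\begin{Def}\label{def:over}
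Let $\cA$ be a $C^*$-algebra with a unital $*$-homomorphism from $\ell^\infty(X)$ to its multiplier algebra. Put
\[
\cA_R=\{T\in\cA:\chi_YT\chi_Z=0\text{ whenever $Y$ and $Z$ are $R$-apart}\}.
\]
We call $\cA$ a \emph{$C^*$-algebra over $X$} if $\bigcup_R\cA_R$ is dense in $\cA$. The \emph{geometric part} $\cJ^\circ$ of a closed ideal $\cJ\subseteq\cA$ is the closure of $\bigcup_R(\cJ\cap\cA_R)$.
\end{Def}

Since $\cA_R^*=\cA_R$ and $\cA_R\cA_{R'}\subseteq\cA_{R+R'}$, the geometric part is a closed ideal. Both $C^*(X)$ and $C^*_u(X)$ are $C^*$-algebras over $X$. Here is the general form of our main result.

\begin{Thm}\label{thm:main}
Let $\cJ$ be a closed ideal in a $C^*$-algebra $\cA$ over $X$. Suppose that for all $R,h>0$ there is $Y\subseteq X$ such that $\chi_Y\cJ\subseteq\cJ^\circ$ and the $(R,h)$-expanders in $X\setminus Y$ have bounded cardinality. Then the inclusion induces an isomorphism
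\[
K_*(\cJ^\circ)\to K_*(\cJ).
\]
In particular, taking $Y=\emptyset$, this holds for all $\cA$ and $\cJ$ if $X$ contains no expanders.
\end{Thm}

\subsection{Two estimates}

Let $\cA$ be a $C^*$-algebra over $X$. The next two lemmas are versions of familiar facts about Roe algebras; compare the treatment of ideals in \cite{CW}.

\begin{Lem}\label{lem:commutator}
Let $X'\subseteq X$ and $T=\chi_{X'}T\chi_{X'}\in\cA_R$. Let $V$ be a finite-dimensional Hilbert space, and let $v:X\to B(V)$ take finitely many values. If $\|v_x-v_y\|\le\eps$ for all $x,y\in X'$ with $d(x,y)\le R$, then
\[
\|[v,T\ox1]\|\le N_{2R}^2\,\eps\,\|T\|.
\]
\end{Lem}

\begin{proof}
Partition $X'$ into at most $N_{2R}$ sets $X_i$, in each of which distinct points have distance greater than $2R$. Fix $i,j$ and put $T_{ij}=\chi_{X_i}T\chi_{X_j}$. The pairs in $X_j\times X_i$ at distance at most $R$ form the graph of a bijection $t$ from a subset $X_j'\subseteq X_j$ onto a subset of $X_i$. By the definition of $\cA_R$,
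\begin{equation}\label{eq:normaliser}
T_{ij}=T_{ij}\chi_{X_j'},\qquad T_{ij}\chi_Z=\chi_{t(Z)}T\chi_Z=\chi_{t(Z)}T_{ij}\quad(Z\subseteq X_j').
\end{equation}
Hence $[v,T_{ij}\ox1]=(T_{ij}\ox1)(v\circ t-v)\chi_{X_j'}$, which has norm at most $\eps\|T\|$. Now sum over $i$ and $j$.
\end{proof}

\begin{Lem}\label{lem:blocks}
Let $D\subseteq X$ be partitioned into blocks of diameter at most $s$. Let $\cF$ range over the finite partitions of $D$ into unions of blocks, directed by refinement. Then
\[
\Theta(T)=\lim_{\cF}\sum_{F\in\cF}\chi_FT\chi_F
\]
exists in norm for every $T\in\cA$. The map $\Theta$ is contractive, and $\Theta(\cJ)\subseteq\cJ^\circ$ for every closed ideal $\cJ$. If distinct blocks are $R$-apart, then
\[
\dist(\chi_DT\chi_D,\cJ^\circ)\le2\|T-T'\|\qquad(T\in\cJ,\ T'\in\cA_R).
\]
\end{Lem}

\begin{proof}
Each of the finite sums is a contraction that preserves closed ideals. Given $r$, bounded geometry provides a partition $\cF$ in which distinct blocks of the same class are $r$-apart. For $T\in\cA_r$ the net is constant beyond this $\cF$. By density, it converges for all $T$.

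Suppose that $Y$ and $Z$ are $s$-apart. No block meets both, so eventually no class of $\cF$ meets both, and $\chi_Y\Theta(T)\chi_Z=0$. Thus $\Theta(\cJ)\subseteq\cJ\cap\cA_s$. Finally, if the blocks are $R$-apart, then $\Theta(T')=\chi_DT'\chi_D$. Therefore $\|\chi_DT\chi_D-\Theta(T)\|\le2\|T-T'\|$.
\end{proof}

\subsection{Reduction to virtual lines}

By the components of a set of vertices we mean the connected components of the subgraph that it induces.

\begin{Def}\label{def:line}
An \emph{$\eps$-virtual line} on a graph consists of the following data:
\begin{itemize}
\item a finite-dimensional Hilbert space $V$, with projections $q\perp e$ such that $\rank e=1$;
\item finitely many pairwise orthogonal projections $E_j$ on $V$ with sum $1$, and for each $j$ a set $D_j$ of vertices whose components have uniformly bounded cardinality;
\item a map $x\mapsto v_x\in B(V)$ on the vertices, taking finitely many values.
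\end{itemize}
They are required to satisfy:
\begin{itemize}
\item[(V1)] $v_x^*v_x=q+e$ for all $x$;
\item[(V2)] $\|v_x-v_y\|\le\eps$ for all adjacent $x,y$;
\item[(V3)] $\big\|(v_xv_x^*-q)\sum_{j:\,x\notin D_j}E_j\big\|\le\eps$ for all $x$.
\end{itemize}
\end{Def}

\begin{Thm}\label{thm:line}
For all $N\ge1$ and $\eps>0$ there is $h>0$ with the following property. Every countable graph of degree at most $N$ whose $h$-expanders have bounded cardinality carries an $\eps$-virtual line.
\end{Thm}

Theorem \ref{thm:line} is proved in Section \ref{sec:construction}. We first deduce the main theorem from it.

\begin{proof}[Proof of Theorem \ref{thm:main}]
By the six-term sequence, we must show that $\cQ=\cJ/\cJ^\circ$ has zero $K$-theory. Taking matrices or suspensions preserves the hypothesis and commutes with taking geometric parts. So it suffices to prove that $[u]=0$ in $K_1(\cQ)$ for every unitary $u=1+\dot T$ with $\dot T\in\cQ$.

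Lift $\dot T$ to $T\in\cJ$ with $\|T\|\le2$. Choose $R>0$ and $T'\in\cA_R$ with $\|T-T'\|\le1/100$. Put $\eps=1/(10N_{2R}^2)$. Let $h$ be given by Theorem \ref{thm:line} for $N_R$ and $\eps$, and let $Y$ be given by the hypothesis. Put $X'=X\setminus Y$. Compressing $T$ and $T'$ by $\chi_{X'}$ does not change $\dot T$, so we assume that both are so compressed.

Take an $\eps$-virtual line on the $R$-graph of $X'$, and put $v_x=q+e$ for $x\in Y$. Then $v$ and $\chi=\sum_j\chi_{D_j}\ox E_j$ are multipliers of $\cQ\ox B(V)$. Lemma \ref{lem:commutator}, applied to $T'$, gives
\[
\|[v^*,\dot T\ox1]\|\le\tfrac2{100}+\tfrac3{10}.
\]
Lemma \ref{lem:blocks}, applied to the components of $D_j$, gives $\|\chi_{D_j}\dot T\chi_{D_j}\|\le1/50$. Since $u$ is unitary, $\dot T\dot T^*=-\dot T-\dot T^*$. Hence
\[
\|\chi(\dot T\ox1)\|\le\max_j\|\chi_{D_j}\dot T\|\le\tfrac15.
\]
Together with (V3), this yields $\|(vv^*-q)(\dot T\ox1)\|\le\frac15+2\eps\le\frac25$. Consequently
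\[
\|v(\dot T\ox1)v^*-\dot T\ox q\|<1.
\]

By (V1), the map $a\mapsto v(a\ox1)v^*$ is a $*$-homomorphism. It is conjugate to $a\mapsto a\ox(q+e)$ by the partial isometry $v$, so the two induce the same map on $K$-theory. Unitaries at distance less than $1$ are homotopic. So in $K_1(\cQ\ox B(V))\cong K_1(\cQ)$ we have
\[
(\rank q+1)[u]=[1+v(\dot T\ox1)v^*]=[1+\dot T\ox q]=(\rank q)[u].
\]
Therefore $[u]=0$.
\end{proof}

\section{Expanding means and the construction of virtual lines}\label{sec:construction}

In this section $X$ is a non-empty countable graph of degree at most $N$. We write $\dist$ for its path distance, which may be infinite. For $A\subseteq X$ we use the following notation:
\begin{itemize}
\item $A^c$ is the complement of $A$, and $A^{+r}$ is its closed $r$-neighbourhood;
\item $\partial A$ is the set of points of $A$ with a neighbour outside $A$;
\item $A_{\le m}$ is the union of the components of $A$ that have at most $m$ points.
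\end{itemize}

Put $n=2N$ and $\kappa=2n(n+1)$. A proper edge colouring gives involutions $\sigma_1,\dots,\sigma_n$ of $X$ such that each $\sigma_ix$ is equal or adjacent to $x$, and each neighbour of $x$ equals $\sigma_ix$ for exactly one $i$. Let $\cC$ be the convex set of strictly positive probability measures $\lambda\in\ell^1(X)$ with
\[
\lambda(\sigma_ix)\le2n\,\lambda(x)\qquad\text{for all $i$ and $x$}.
\]
Every $\lambda\in\cC$ satisfies
\begin{equation}\label{eq:growth}
\lambda(A^{+r})\le\kappa^r\lambda(A).
\end{equation}

\subsection{Step 1. A local witness for a single measure}

Fix $\lambda\in\cC$. Define a Markov kernel $M=M_\lambda$ by
\begin{equation}\label{eq:markov}
M(x,\sigma_ix)=\frac1{2n}\min\Big\{1,\frac{\lambda(\sigma_ix)}{\lambda(x)}\Big\}\qquad(\sigma_ix\ne x),
\end{equation}
with the remaining mass placed at $x$. It is reversible for $\lambda$, and $M(x,x)\ge1/2$. So $0\le M\le1$ as an operator on $\ell^2(X,\lambda)$. Put
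\[
\per_k(A)=\sum_{x\in A,\,y\notin A}\lambda(x)M^k(x,y),\qquad\per=\per_1.
\]
Then
\begin{equation}\label{eq:per}
\per_k(A)=\per_k(A^c)\le\min\{\lambda(A),\lambda(A^c)\},\qquad\lambda(\partial A)\le4n^2\per(A).
\end{equation}

The first lemma is a weighted form of the fact that graphs without expanders have sublinear separators \cite{Hume}.

\begin{Lem}\label{lem:cut}
For $0<\eta<1$ there is $h=h(N,\eta)>0$ with the following property. Suppose that every $h$-expander in $X$ has at most $m$ points, and let $\lambda\in\cC$. Then every finite non-empty $F\subseteq X$ has a partition into non-empty sets $B_j$ with
\[
\#B_j\le\max\{\eta\#F,m\},\qquad\sum_j\per(B_j)\le\per(F)+\eta\lambda(F).
\]
\end{Lem}

\begin{proof}
The difference $\sum_j\per(B_j)-\per(F)$ is the sum of $\lambda(x)M(x,y)$ over the ordered pairs in $F$ that lie in different pieces. Put $L=2\log(2n)/\eta$, $\theta=\eta e^{-L}/2$ and $h=\theta^2$.

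First divide $F$ into slices according to the value of $\lfloor(t+\log\lambda(x))/L\rfloor$. If $t$ is uniformly distributed in $[0,L]$, each edge is cut with probability at most $\eta/2$. So for some $t$ the slicing contributes at most $\eta\lambda(F)/2$.

Let $F'$ be a slice. Repeatedly split any piece $B$ with $\#B>\max\{\theta\#F',m\}$. Such a piece is not an $h$-expander, so we can choose $B=B'\sqcup B''$ with
\[
e(B',B'')<h\min\{\#B',\#B''\}\le2h\frac{\#B'\,\#B''}{\#B}\le2\theta\frac{\#B'\,\#B''}{\#F'}.
\]
Each pair of points is separated at most once. Hence at most $\theta\#F'$ edges are cut in total. A cut edge $\{x,y\}$ contributes
\[
2\lambda(x)M(x,y)\le\lambda(x)\le e^L\lambda(F')/\#F'.
\]
So the splitting of $F'$ contributes at most $\eta\lambda(F')/2$.
\end{proof}

Next we express the absence of expanders by a local quantity. As in Kun's argument \cite{Kun}, we take a smallest set with small perimeter and smooth it with the random walk.

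\begin{Pro}\label{pro:witness}
For every $C\ge1$ there are $h,\delta_0>0$ and $k\ge1$, depending only on $N$ and $C$, with the following property. Suppose that every $h$-expander in $X$ has at most $m$ points. Then for each $\lambda\in\cC$ there is $A\subseteq X$ such that
\[
H_\lambda(A):=\per_k(A)+\lambda(A_{\le m})-C\lambda(\partial A)\ge\delta_0.
\]
\end{Pro}

\begin{proof}
Put $a=1/(16n^2C)$ and choose an integer $k\ge(32/a)^2$. Put
\[
\eta=\tfrac12\min\{a,(n+1)^{-k}\},\qquad\delta_0=a\kappa^{-k}/40,
\]
and take $h=h(N,\eta)$ from Lemma \ref{lem:cut}. Suppose that $H_\lambda(A)<\delta_0$ for all $A$.

Call a finite non-empty set $A$ \emph{useful} if $H_\lambda(A)\ge\lambda(A)/4$. Let $Z$ be the union of a maximal family of useful sets at mutual distances greater than $k$. The function $H_\lambda$ is additive over this family, so $\lambda(Z)/4\le H_\lambda(Z)<\delta_0$. By \eqref{eq:growth}, $\lambda(Z^{+k})<a/10$. Choose a finite set $Y_0\subseteq X\setminus Z^{+k}$ with $\lambda(Y_0^c)<a/10$. No subset of $Y_0$ is useful, and $\per(Y_0)\le\frac a4\lambda(Y_0)$ by \eqref{eq:per}.

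Let $Y$ minimize $\per(Y)/\lambda(Y)$ among the non-empty subsets of $Y_0$, and let $\beta\le a/4$ be the minimum. For any $S\subseteq X$ we have
\[
\per(Y\cap S)+\per(Y\setminus S)\le\per(Y)+2\per(S),
\qquad\per(Y\setminus S)\ge\beta\lambda(Y\setminus S).
\]
Therefore
\begin{equation}\label{eq:intersect}
\per(Y\cap S)\le\tfrac a4\lambda(Y\cap S)+2\per(S).
\end{equation}

Let $A\subseteq Y$ be a non-empty set of least cardinality with $\per(A)\le a\lambda(A)$. Then $C\lambda(\partial A)\le\lambda(A)/4$ by \eqref{eq:per}. Since $A$ is not useful,
\[
\per_k(A)+\lambda(A_{\le m})<\lambda(A)/2.
\]
In particular $\#A>m$. Moreover, the function $g=M^k\chi_A$ satisfies $\int_Ag\,d\lambda\ge\lambda(A)/2$. With $S_t=\{g^2>t\}$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:mass}
\int_0^\infty\lambda(Y\cap S_t)\,dt=\int_Yg^2\,d\lambda\ge\lambda(A)/4.
\end{equation}
Since $(1-s)s^{2k}\le1/(2k)$ on $[0,1]$, we have $\langle(1-M)g,g\rangle\le\lambda(A)/(2k)$. Also $\|g\|^2\le\lambda(A)$. Hence
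\begin{equation}\label{eq:coarea}
\begin{aligned}
\int_0^\infty\per(S_t)\,dt&=\frac12\sum_{x,y}\lambda(x)M(x,y)\,|g(x)^2-g(y)^2|\\
&\le\langle(1-M)g,g\rangle^{1/2}\,(2\|g\|^2)^{1/2}\le\lambda(A)/\sqrt k.
\end{aligned}
\end{equation}

By \eqref{eq:mass} and \eqref{eq:coarea}, there is $t>0$ such that $A'=Y\cap S_t$ is non-empty and $\per(S_t)\le4\lambda(A')/\sqrt k$. By \eqref{eq:intersect}, $\per(A')\le\frac a2\lambda(A')$. Since $A'\subseteq A^{+k}$, we have $\eta\#A'\le\#A/2$. Lemma \ref{lem:cut} therefore partitions $A'$ into sets $B_j$ with $\#B_j<\#A$ and $\sum_j\per(B_j)\le a\lambda(A')$. One of these sets contradicts the minimality of $A$.
\end{proof}

\subsection{Step 2. From measures to means}

A \emph{mean} is a state on $\ell^\infty(X)$, or equivalently a Radon probability measure on $\beta X$. The means form a compact set in the weak$^*$ topology. The set $A$ in Proposition \ref{pro:witness} depends on $\lambda$, so we cannot simply let $\lambda$ converge to a mean. The next lemma removes this dependence.

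Call a function $\phi(x,A)$ of $x\in X$ and $A\subseteq X$ \emph{$r$-local} if it depends only on $x$ and $A\cap\{x\}^{+r}$. For $\eta>0$ and a tuple $c$ of functions $c_1,\dots,c_n:X\to[0,2n]$, define the convex set
\[
\Lambda(c,\eta)=\Big\{\lambda\in\cC:\sum_i\sum_x|\lambda(\sigma_ix)-c_i(x)\lambda(x)|<\eta\Big\}.
\]

\begin{Lem}\label{lem:common}
Let $\eta>0$.
\begin{itemize}
\item[(1)] Every mean $\mu$ in the closure of $\cC$ lies in the closure of $\Lambda(c,\eta)$ for some $c$.
\item[(2)] Let $\phi$ be $r$-local with $|\phi|\le b$. For every $c$ there is one set $A\subseteq X$ such that
\[
\int\phi(x,A')\,d\lambda(x)\le\int\phi(x,A)\,d\lambda(x)+4b\kappa^r\eta
\]
for all $A'\subseteq X$ and all $\lambda\in\Lambda(c,\eta)$.
\end{itemize}
\end{Lem}

\begin{proof}
(1) On $\beta X$ we have $(\sigma_i)_*\mu\le2n\mu$. Approximating the Radon--Nikodym derivatives in $L^1(\mu)$ by continuous functions, we find $c_i:X\to[0,2n]$ with
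\[
\sum_i\|(\sigma_i)_*\mu-c_i\mu\|<\eta.
\]
We now use Day's convexity argument \cite{Day}. Define $\Delta:\ell^1(X)\to\ell^1(X\times\{1,\dots,n\})$ by $\Delta\lambda=((\sigma_i)_*\lambda-c_i\lambda)_i$. Then $\|\Delta^{**}\mu\|<\eta$. Suppose that a convex neighbourhood $O$ of $\mu$ misses $\Lambda(c,\eta)$. By the Hahn--Banach theorem there is a functional $f$ of norm one with $\langle\Delta\lambda,f\rangle\ge\eta$ for all $\lambda\in\cC\cap O$. Letting $\lambda\to\mu$ gives $\langle\Delta^{**}\mu,f\rangle\ge\eta$, a contradiction.

(2) For $\lambda\in\ell^1(X)$, the function $A\mapsto\int\phi(x,A)\,d\lambda(x)$ is continuous on the compact space $2^X$. So it suffices to find a set $A$ that works for finitely many measures $\lambda_1,\dots,\lambda_p\in\Lambda(c,\eta)$.

For $t$ in the simplex of probability vectors on $\{1,\dots,p\}$, put
\[
w_t=\sum_jt_j\lambda_j,\qquad f_t(x)=\sum_i\Big|\frac{w_t(\sigma_ix)}{w_t(x)}-c_i(x)\Big|.
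\]
The functions $f_t$ are uniformly bounded and pointwise continuous in $t$. Hence the sets $F_j=\{t:\int f_t\,d\lambda_j\le\eta\}$ are closed. Since $w_t\in\Lambda(c,\eta)$,
\[
\sum_jt_j\int f_t\,d\lambda_j=\int f_t\,dw_t<\eta.
\]
So every $t$ lies in some $F_j$ with $t_j>0$. By the Knaster--Kuratowski--Mazurkiewicz lemma \cite{KKM}, closed sets with this property have a common point $t$. Put $w=w_t$, and let $A$ maximize $\int\phi(x,A)\,dw(x)$.

Fix $\lambda=\lambda_j$ and put $u=\lambda/w$. Then
\[
w(\sigma_ix)\big(u(x)-u(\sigma_ix)\big)
=\lambda(x)\Big(\frac{w(\sigma_ix)}{w(x)}-c_i(x)\Big)+\big(c_i(x)\lambda(x)-\lambda(\sigma_ix)\big).
\]
Summing absolute values and substituting $\sigma_ix$ for $x$, we get
\[
\sum_i\sum_xw(x)\,|u(x)-u(\sigma_ix)|\le2\eta.
\]
Let $\osc(x)$ be the difference between the maximum and the minimum of $u$ on $\{x\}^{+r}$. It is at most $\sum_{y\in\{x\}^{+r}}\sum_i|u(y)-u(\sigma_iy)|$. For $y\in\{x\}^{+r}$ we have $w(x)\le(2n)^rw(y)$, and each $y$ lies in at most $(n+1)^r$ such balls. Therefore
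\begin{equation}\label{eq:osc}
\sum_xw(x)\osc(x)\le2\kappa^r\eta.
\end{equation}

For $s>0$, let $G_s=\{u>s\}$, and let $B_s$ be the set of $x$ for which $\{x\}^{+r}$ meets both $G_s$ and its complement. Given $A'$, compare the maximizer $A$ with the set $(A'\cap G_s)\cup(A\setminus G_s)$. By locality,
\[
\sum_{x\in G_s}w(x)\big(\phi(x,A')-\phi(x,A)\big)\le2b\,w(B_s).
\]
Integrate over $s>0$. The left side becomes $\int(\phi(x,A')-\phi(x,A))\,d\lambda(x)$. The right side becomes $2b\sum_xw(x)\osc(x)$, and \eqref{eq:osc} completes the proof.
\end{proof}

Call a mean $\mu$ \emph{$C_0$-expanding} if
\begin{equation}\label{eq:expanding}
\min\{\mu(A),\mu(A^c)\}\le C_0\,\mu(\partial A)
\end{equation}
for all $A\subseteq X$.

\begin{Pro}\label{pro:atom}
For every $C_0>0$ there is $h=h(N,C_0)>0$ with the following property. If the $h$-expanders in $X$ have bounded cardinality, then there is $\delta>0$ such that every $C_0$-expanding mean has an atom in $\beta X$ of mass greater than $\delta$.
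\end{Pro}

\begin{proof}
Put $C_1=2C_0+\kappa$ and $C=2C_1$. Take $h,\delta_0,k$ from Proposition \ref{pro:witness}. Let $m$ bound the cardinalities of the $h$-expanders, and put $\delta=\kappa^{-m}/4$. Suppose that $\mu_0$ is $C_0$-expanding and that all its atoms have mass at most $\delta$.

We first smooth $\mu_0$. Let $Q=\frac1n\sum_i(\sigma_i)_*$ and
\[
\mu=\sum_{j\ge0}2^{-j-1}Q^j\mu_0,\qquad\text{so that}\quad2\mu=\mu_0+Q\mu.
\]
The map $\mu_0\mapsto\mu$ is weak$^*$ continuous. It sends the dense set of strictly positive probability measures into $\cC$. Hence $\mu$ lies in the closure of $\cC$ and satisfies \eqref{eq:growth}. The $\sigma_i$ extend to bijections of $\beta X$, so the atoms of $\mu$ have mass at most $\delta$. Also $\mu_0\le2\mu$ and
\[
|\mu(A)-\mu_0(A)|=|Q\mu(A)-\mu(A)|\le\mu((\partial A)^{+1})\le\kappa\mu(\partial A).
\]
Thus $\mu$ is $C_1$-expanding.

By regularity of $\mu$ and compactness of $\beta X$, there is a finite partition of $X$ into cells $P$ with $\mu(P)<2\delta$. Given $A\subseteq X$, assign each component of $A_{\le m}$ to one cell that it meets. This divides $A_{\le m}$ into sets $A_P\subseteq P^{+m}$ with $\mu(A_P)\le1/2$ and $\partial A_P=A_P\cap\partial A$. Applying the expansion inequality to each of them gives $\mu(A_{\le m})\le C_1\mu(\partial A)$. Hence
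\begin{equation}\label{eq:upper}
\min\{\mu(A),\mu(A^c)\}+\mu(A_{\le m})\le C\mu(\partial A)\qquad\text{for all }A\subseteq X.
\end{equation}

Put $r=\max\{k,m\}$, and choose $\eta>0$ with $2k\eta+4(C+2)\kappa^r\eta\le\delta_0/2$. By Lemma \ref{lem:common}(1), $\mu$ lies in the closure of some $\Lambda=\Lambda(c,\eta)$. Define a Markov kernel $M_c$ by \eqref{eq:markov}, with $c_i(x)$ in place of $\lambda(\sigma_ix)/\lambda(x)$. The function
\[
\phi(x,A)=\chi_A(x)\,(M_c^k\chi_{A^c})(x)+\chi_{A_{\le m}}(x)-C\chi_{\partial A}(x)
\]
is $r$-local, and $|\phi|\le C+2$.

Let $\lambda\in\Lambda$. Then $\sum_{x,y}\lambda(x)|M_\lambda(x,y)-M_c(x,y)|\le\eta$. The operator $M_\lambda$ is contractive on $\ell^1(X,\lambda)$, and $M_c$ is contractive on $\ell^\infty(X)$. The identity
\[
M_\lambda^k-M_c^k=\sum_{j=0}^{k-1}M_\lambda^j(M_\lambda-M_c)M_c^{k-1-j}
\]
therefore gives $|H_\lambda(A)-\int\phi(x,A)\,d\lambda(x)|\le k\eta$ for all $A$.

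Now let $A$ be the set given by Lemma \ref{lem:common}(2). By Proposition \ref{pro:witness} and the choice of $\eta$, we have $H_\lambda(A)\ge\delta_0/2$ for every $\lambda\in\Lambda$. By \eqref{eq:per},
\[
\min\{\lambda(A),\lambda(A^c)\}+\lambda(A_{\le m})\ge C\lambda(\partial A)+\delta_0/2\qquad(\lambda\in\Lambda).
\]
Since $A$ is fixed, we may let $\lambda\to\mu$. This contradicts \eqref{eq:upper}.
\end{proof}

\subsection{Step 3. A field of inner products}

Fix $0<\eps\le1/4$; we shall construct a $10\eps$-virtual line. Put $C_0=2\eps^{-2}$ and let $h=h(N,C_0)$ be as in Proposition \ref{pro:atom}. Assume that the $h$-expanders in $X$ have bounded cardinality, and let $\delta$ be given by that proposition. Put $S_0=(2\eps^2\delta)^{-1/2}$, and fix an integer $S\ge2S_0+\eps^{-2}$.

We choose three finite partitions of $X$. Let $\cP_0$ be one in which distinct points of the same cell have distance greater than $4S$. For $P\in\cP_0$ put
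\[
\rho_P(x)=\min\{\dist(x,P),2S\},\qquad D_P=\{x:\rho_P(x)<2S\}.
\]
Each component of $D_P$ lies in a ball of radius $2S$. Let $\cP_1$ be the partition into the joint level sets of the functions $\rho_P$.

The means that give mass at most $\delta$ to every cell of $\cP_1$ form a compact set. By Proposition \ref{pro:atom}, each of them violates \eqref{eq:expanding} for some $A$. This is an open condition, so finitely many sets $A$ suffice. Hence $\cP_1$ has a finite refinement $\cP$ with the following property.
\begin{itemize}
\item[$(*)$] A mean that satisfies \eqref{eq:expanding} for all unions $A$ of cells of $\cP$ gives mass greater than $\delta$ to some cell of $\cP_1$.
\end{itemize}

Choose $l$ with $2l\ge\#\cP$. Attach to the cells of $\cP$ linearly independent vectors in $\IR^{2l}$ of Euclidean length at most $\eps/2$, and let $a_x$ be the vector of the cell containing $x$. For each real function $f$ that is constant on the cells of $\cP$, choose a linear functional $\ell_f$ with $\ell_f(a_x)=f(x)$. Define a seminorm and open sets by
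\[
\|z\|_0=\max_{P\in\cP_0}|\ell_{\rho_P}(z)|,\qquad O_x=\{z\in\IR^{2l}:\|z-a_x\|_0<S\}.
\]
If $y\in P\in\cP_0$, then $\rho_P(x)\le\|a_x-a_y\|_0$. Therefore
\begin{equation}\label{eq:overlap}
y\in P\ \text{ and }\ O_x\cap O_y\ne\emptyset\quad\Longrightarrow\quad x\in D_P.
\end{equation}

\begin{Lem}\label{lem:forms}
There is a continuous family $(g_z)_{z\in\IR^{2l}}$ of positive definite quadratic forms on $\IR^{2l}$, equal to the Euclidean form outside a compact set, such that $g=g_z$ satisfies
\begin{align}
g(a_x-a_y)&<\eps^2\big(2+g(z-a_x)+g(z-a_y)\big)&&\text{for all adjacent }x,y,\label{eq:slow}\\
g(z-a_x)&>\eps^{-2}&&\text{for all $x$ with }z\notin O_x.\label{eq:far}
\end{align}
\end{Lem}

\begin{proof}
Fix $z$, and call $x$ \emph{far} if $z\notin O_x$. There are only finitely many distinct inequalities, and each is affine in $g$. Suppose that no positive semidefinite form satisfies them all. By convex separation there are finitely supported non-negative weights $\nu$ on ordered pairs of adjacent points and $\omega$ on far points, not both zero, such that
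\begin{multline*}
\sum_{x,y}\nu(x,y)\Big(g(a_x-a_y)-\eps^2\big(2+g(z-a_x)+g(z-a_y)\big)\Big)\\
+\sum_x\omega(x)\big(\eps^{-2}-g(z-a_x)\big)\ge0
\end{multline*}
for every positive semidefinite $g$. We may take $\nu$ symmetric. Put $\mu(x)=\sum_y\nu(x,y)$. Taking $g=0$ gives
\begin{equation}\label{eq:weights}
\omega(X)\ge2\eps^4\mu(X).
\end{equation}
Taking $g=t\ell^2$ for a linear functional $\ell$, and letting $t\to\infty$, gives
\begin{equation}\label{eq:poincare}
\sum_x\big(2\eps^2\mu(x)+\omega(x)\big)\,\ell(z-a_x)^2\le\sum_{x,y}\nu(x,y)\,\ell(a_x-a_y)^2.
\end{equation}
If $\nu=0$, this forces $z=a_x$ for a far point $x$, which is impossible. So we can normalize the weights to have $\mu(X)=1$.

Let $A$ be a union of cells of $\cP$. Taking $\ell=\ell_{\chi_A}$ in \eqref{eq:poincare} gives $\eps^2\mu(A)\mu(A^c)\le\mu(\partial A)$, and hence \eqref{eq:expanding}. By $(*)$, some cell of $\cP_1$ has mass greater than $\delta$. Let $y$ be a point of that cell. For every $1$-Lipschitz function $f$ that is constant on the cells of $\cP_1$, inequality \eqref{eq:poincare} yields
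\begin{equation}\label{eq:test}
|\ell_f(z-a_y)|\le S_0,\qquad\sum_x\omega(x)\,\ell_f(z-a_x)^2\le1.
\end{equation}
Taking $f=\rho_P$ shows that $\|z-a_y\|_0\le S_0$. Now take
\[
f(x)=\|a_x-a_y\|_0=\max_P|\rho_P(x)-\rho_P(y)|.
\]
For far $x$ we have $f(x)\ge S-S_0$. Since $f(y)=0$, it follows that $|\ell_f(z-a_x)|\ge S-2S_0\ge\eps^{-2}$. By \eqref{eq:weights}, the sum in \eqref{eq:test} is then at least $2$. This is a contradiction.

So for each $z$ some positive semidefinite form satisfies \eqref{eq:slow} and \eqref{eq:far}. Since the inequalities are strict, we can make it positive definite. For fixed $g$, the set of $z$ at which they hold is open. For fixed $z$, the set of solutions $g$ is convex. The Euclidean form satisfies \eqref{eq:slow} for all $z$, and \eqref{eq:far} for all large $z$. A partition of unity now gives the required family.
\end{proof}

Let $G_z$ be the positive matrix of $g_z$. Identify $\IR^{2l}\cup\{\infty\}$ with the unit sphere $\IS\subseteq\IR^{2l+1}$ by stereographic projection. For $x\in X$ and $0\le t\le2$, define $F_{x,t}:\IS\to\IS$ by $F_{x,t}(\infty)=\infty$ and
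\[
F_{x,t}(z)=\begin{cases}z-ta_x,&0\le t\le1,\\[2pt]
\big((2-t)I+(t-1)G_z\big)^{1/2}(z-a_x),&1\le t\le2.\end{cases}
\]
This is jointly continuous in $(t,z)$, because $G_z=I$ for large $z$.

Let $\gamma_0,\dots,\gamma_{2l}$ be anticommuting self-adjoint unitaries on $\IC^{2^l}$, and let
\[
b(s)=\tfrac12\Big(1+\sum_is_i\gamma_i\Big)\qquad(s\in\IS)
\]
be the Bott projection. The class $[b]-[b(\infty)]$ generates $\widetilde K^0(\IS)\cong\IZ$ \cite{ABS}. The norm $\|b(s)-b(s')\|$ is half the chordal distance from $s$ to $s'$. In stereographic coordinates this means
\begin{equation}\label{eq:chord}
\|b(\xi)-b(\xi')\|^2=\frac{|\xi-\xi'|^2}{(1+|\xi|^2)(1+|\xi'|^2)},\qquad
\|b(\xi)-b(\infty)\|^2=\frac1{1+|\xi|^2}.
\end{equation}

\begin{Cor}\label{cor:bott}
The projections $b_{x,t}=b\circ F_{x,t}\in M_{2^l}(C(\IS))$ are continuous in $t$, and depend on $x$ only through its cell in $\cP$. Moreover:
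\begin{itemize}
\item[(1)] $b_{x,0}=b$;
\item[(2)] $\|b_{x,t}-b_{y,t}\|\le2\eps$ for adjacent $x,y$ and all $t$;
\item[(3)] $\|b_{x,2}(z)-b(\infty)\|\le\eps$ for $z\in\IS\setminus O_x$.
\end{itemize}
\end{Cor}

\begin{proof}
Only (2) and (3) need an argument. For adjacent $x,y$, the vectors $\xi=F_{x,t}(z)$ and $\xi'=F_{y,t}(z)$ satisfy
\[
|\xi-\xi'|^2\le\eps^2(2+|\xi|^2+|\xi'|^2).
\]
For $t\le1$ this holds because $|a_x-a_y|\le\eps$. For $t\ge1$ it holds because both $g_z$ and the Euclidean form satisfy \eqref{eq:slow}. Now (2) follows from \eqref{eq:chord}. Statement (3) follows from \eqref{eq:far} and \eqref{eq:chord}.
\end{proof}

\subsection{Step 4. From Bott projections to matrices}

The following form of Bott periodicity is well known. We include a proof based on the fuzzy sphere \cite{Mad}. Maps are extended to matrices entry by entry.

\begin{Lem}\label{lem:quantize}
There are finite-dimensional Hilbert spaces $H_j$ and unital completely positive maps $\psi_j:C(\IS)\to B(H_j)$ with $\|\psi_j(ff')-\psi_j(f)\psi_j(f')\|\to0$ for all $f,f'$, such that the following holds. For large $j$, the spectral projection of $\psi_j(b)$ for $[1/2,1]$ has rank equal to $1+\rank\psi_j(b(\infty))$.
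\end{Lem}

\begin{proof}
Let $J_1,J_2,J_3$ be the standard self-adjoint generators of the spin $j$ representation of $SU(2)$ on $\IC^{2j+1}$, where $j\ge1$ is an integer. The contractions $J_i/j$ asymptotically commute, and their squares add up to $1+1/j$. They therefore define a unital $*$-homomorphism
\[
C(S^2)\to\prod_jM_{2j+1}\Big/\bigoplus_jM_{2j+1}.
\]
Let $\tau_i$ be the Pauli matrices. The operator $\sum_i\tau_i\ox J_i$ has the eigenvalue $j$ with multiplicity $2j+2$, and the eigenvalue $-j-1$ with multiplicity $2j$. So the generator $\zeta=[\frac12(1+\sum_is_i\tau_i)]-[1]$ of $\widetilde K^0(S^2)$ is sent to a class whose sequence of ranks is eventually $1$.

Put $H_j=(\IC^{2j+1})^{\ox l}$. The $l$-fold tensor product is a $*$-homomorphism
\[
C((S^2)^l)\to\prod_jB(H_j)\Big/\bigoplus_jB(H_j).
\]
It sends the external product $\zeta^{\times l}$ to a class whose ranks are eventually $1$. By Bott periodicity, $\zeta^{\times l}$ is the pullback of a generator of $\widetilde K^0(\IS)$ under the quotient map $(S^2)^l\to S^2\wedge\dots\wedge S^2\cong\IS$. After composing with a reflection if necessary, this generator is $[b]-[b(\infty)]$. Since $C(\IS)$ is separable and nuclear, the Choi--Effros theorem \cite{CE} lifts the resulting $*$-homomorphism on $C(\IS)$ to a unital completely positive map $(\psi_j)_j$.
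\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:line}]
The projections $b_{x,t}$ form a compact set, because $\cP$ is finite. So we can choose $\psi=\psi_j$ such that the rank statement of Lemma \ref{lem:quantize} holds and
\begin{equation}\label{eq:almost}
\|\psi(b_{x,t})-\psi(b_{x,t})^2\|\le\eps^2\qquad\text{for all }x,t.
\end{equation}
Put $W=\IC^{2^l}\ox H_j$. Let $p_\infty=\psi(b(\infty))=b(\infty)\ox1$, and let $p_{x,t}$ be the spectral projection of $\psi(b_{x,t})$ for $[1/2,1]$. Then $p_{x,t}$ is continuous in $t$, and $\|p_{x,t}-\psi(b_{x,t})\|\le2\eps^2\le\eps$. By Corollary \ref{cor:bott}, the projection $p_0=p_{x,0}$ is independent of $x$, and
\begin{equation}\label{eq:projections}
\rank p_0=\rank p_\infty+1,\qquad\|p_{x,t}-p_{y,t}\|\le4\eps\quad\text{for adjacent }x,y.
\end{equation}

\emph{Localization.} By Stinespring's theorem, $\psi$ is the compression of a unital representation $\pi$ of $M_{2^l}(C(\IS))$ on a Hilbert space containing $W$. Let $\Pi$ be the projection onto $W$, and extend operators on $W$ by zero. Inequality \eqref{eq:almost} says that $\|\Pi\pi(b_{x,2})(1-\Pi)\|\le\eps$. Also $p_\infty=\Pi\pi(b(\infty))$. Therefore
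\[
\|(p_{x,2}-p_\infty)-\Pi\pi(b_{x,2}-b(\infty))\|\le2\eps.
\]
Choose a Borel partition $(Z_P)_{P\in\cP_0}$ of $\IS$ such that
\[
Z_P\cap\bigcup_{x\in X}O_x\subseteq\bigcup_{y\in P}O_y.
\]
By \eqref{eq:overlap}, $Z_P$ misses $O_x$ whenever $x\notin D_P$. Let $E_P$ be the spectral projection of $\pi|_{C(\IS)}$ corresponding to $Z_P$. Corollary \ref{cor:bott}(3) gives
\begin{equation}\label{eq:localized}
\Big\|(p_{x,2}-p_\infty)\sum_{P:\,x\notin D_P}E_P\Big\|\le3\eps.
\end{equation}
The space $W'=\sum_PE_PW$ is finite-dimensional, contains $W$, and is invariant under each $E_P$. From now on we restrict to it.

\emph{Stacking.} Choose $0=t_0<\dots<t_L=2$ and write $p_x^i=p_{x,t_i}$. Nearby projections are conjugate by a unitary close to $1$. So for a fine enough subdivision there are partial isometries $s_x^i$ on $W$, for $1\le i\le L$, with
\[
(s_x^i)^*s_x^i=1_W-p_x^i,\qquad s_x^i(s_x^i)^*=1_W-p_x^{i-1},\qquad\|s_x^i-(1_W-p_x^i)\|\le\eps.
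\]
We take them to depend only on the cell of $x$ in $\cP$. Let $V=W^L\oplus W'$, with summands numbered $0,\dots,L$. On $W^{L+1}\subseteq V$, with matrix units $e_{ij}$, put
\[
v_x=\sum_{i=0}^Lp_x^i\ox e_{ii}+\sum_{i=1}^Ls_x^i\ox e_{i-1,i},
\]
and extend $v_x$ by zero to $V$. Since $p_x^{i-1}s_x^i=0=s_x^ip_x^i$, we have
\[
v_x^*v_x=p_0\oplus1_W\oplus\dots\oplus1_W,\qquad v_xv_x^*=1_W\oplus\dots\oplus1_W\oplus p_{x,2}.
\]
By \eqref{eq:projections}, $\|v_x-v_y\|\le4\eps+6\eps$ for adjacent $x,y$. This is (V2) with constant $10\eps$.

Put $q=1_{W^L}\oplus p_\infty$. To the pairs $(E_P,D_P)$, add the projection onto $W^L$ paired with the empty set. Since $v_xv_x^*-q=0\oplus(p_{x,2}-p_\infty)$, estimate \eqref{eq:localized} gives (V3).

Finally, $v_x^*v_x$ is independent of $x$ and has rank $\rank q+1$. Choose a rank one projection $e\perp q$. Multiplying every $v_x$ on the right by one suitable unitary achieves (V1), and does not affect (V2) or (V3). This is a $10\eps$-virtual line. The constant $h$ depends only on $N$ and $\eps$, so the theorem follows.
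\end{proof}

\section{The converse and applications}\label{sec:applications}

From now on $X$ is again a metric space with bounded geometry.

\subsection{Expanders are detected by $K$-theory}\label{sec:converse}

Let $A_0,A_1,\dots$ be disjoint $(R,h)$-expanders with $\#A_n\to\infty$. Let $P_n$ be the projection onto the constant functions in $\ell^2(A_n)$. By the discrete Cheeger inequality, the Laplacians of the induced graphs have a uniform spectral gap. Functional calculus therefore gives $\bigoplus_nP_n\in C^*_u(X)$. The entries of $P_n$ equal $1/\#A_n$, so this projection is a ghost. We obtain a $*$-homomorphism
\begin{equation}\label{eq:ghosthom}
\ell^\infty(\IN,\cK(\cH))\to\cG,\qquad(T_n)_n\mapsto\bigoplus_nP_n\ox T_n.
\end{equation}

For a coarse disjoint union of expanders, one detects such ghosts by taking traces block by block. A general space has no such traces on its ghost ideal. We use instead a divisibility argument that goes back to Specker \cite{Spe}.

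\begin{Pro}\label{pro:specker}
If $X$ contains expanders, then $K_0(\cK)\to K_0(\cG)$ is not split injective.
\end{Pro}

\begin{proof}
Lemma \ref{lem:prune} provides a sequence $(A_n)$ as above. Let $e_j$ be a projection of rank $3^j$ on $\cH$, and put
\[
\alpha_k=\Big[\bigoplus_{n\ge k}P_n\ox e_{n-k}\Big]\in K_0(\cG).
\]
Projections over $\ell^\infty(\IN,\cK(\cH))$ with the same sequence of ranks are equivalent. So \eqref{eq:ghosthom} gives $\alpha_k=[P_k\ox e_0]+3\alpha_{k+1}$.

A splitting would be a homomorphism $\theta:K_0(\cG)\to\IZ$ with value $1$ on rank one projections. It would satisfy
\[
2\theta(\alpha_k)+1=3\big(2\theta(\alpha_{k+1})+1\big)\qquad\text{for all }k.
\]
The odd integer $2\theta(\alpha_0)+1$ would then be divisible by every power of $3$, which is impossible.
\end{proof}

\begin{Def}\label{def:away}
Let $U\subseteq\beta X$ be invariant and open. We say that $X$ \emph{has expanders away from $U$} if there are $R,h>0$ such that the complement of every $U$-small set contains arbitrarily large $(R,h)$-expanders.
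\end{Def}

\begin{Pro}\label{pro:trace}
Let $U\subseteq\beta X$ be a non-empty $\sigma$-compact invariant open set, and suppose that $X$ has expanders away from $U$. Then there is an invariant open set $U'\supseteq U$ for which $K_0(\cI(X,U'))\to K_0(\cG(X,U'))$ is not an isomorphism. The same holds for the corresponding ideals of $C^*_u(X)$.
\end{Pro}

\begin{proof}
Write $U=\bigcup_n\overline{Y_n}$ with $Y_0\subseteq Y_1\subseteq\cdots\subseteq X$. Inductively choose $(R,h)$-expanders $A_n$ with $\#A_n\ge n$, such that $A_n$ and $Y_n\cup A_0\cup\dots\cup A_{n-1}$ are $3n$-apart. Put
\[
W_k=Y_k\cup\bigcup_nB(A_n,k),\qquad U_1=\bigcup_k\overline{W_k}.
\]
Then $U_1$ is an invariant open set containing $U$, and the $U_1$-small sets are the subsets of the sets $W_k$.

Let $B_n=B(A_n,n)$. For $n\ge k$ we have $W_k\cap B_n=B(A_n,k)$, and this set is $(3n-2k)$-apart from the rest of $W_k$. So each element of $\chi_{W_k}\IC[X]\chi_{W_k}$ commutes with $\chi_{B_n}$ for large $n$. Hence
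\[
\tau:\cI(X,U_1)\to\prod_n\cK\Big/\bigoplus_n\cK,\qquad T\mapsto(\chi_{B_n}T\chi_{B_n})_n,
\]
is a $*$-homomorphism. It vanishes on $\cI(X,U)$, since $B_n$ misses $Y_k$ for $n\ge k$.

Let $P=\bigoplus_nP_n\ox e_0$ with $\rank e_0=1$. Then $P\in\cI(X,U_1)\cap\cG(X,U)$. The class $\tau_*[P]$ has rank sequence $(1,1,\dots)$, so it is non-zero. Suppose that $i_*$ is surjective for $U$, and choose $\alpha\in K_0(\cI(X,U))$ with $i_*\alpha=[P]$. The class $[P]-\alpha\in K_0(\cI(X,U_1))$ is non-zero, because $\tau_*$ does not annihilate it. It vanishes in $K_0(\cG(X,U_1))$, because $\cG(X,U)\subseteq\cG(X,U_1)$. So one of $U'=U$ and $U'=U_1$ has the required property. The argument applies unchanged when $\cH=\IC$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:intro}]
Theorem \ref{thm:main} gives (1)$\Rightarrow$(2) and (1)$\Rightarrow$(5). The implications (2)$\Rightarrow$(3)$\Rightarrow$(4) are immediate, and (4)$\Rightarrow$(1) is Proposition \ref{pro:specker}. If $X$ contains expanders, then by Lemma \ref{lem:prune} it has expanders away from $U=X$. The uniform case of Proposition \ref{pro:trace} then gives (5)$\Rightarrow$(1).
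\end{proof}

\subsection{Ideals containing a given geometric ideal}

\begin{Cor}\label{cor:local}
For a non-empty invariant open set $U\subseteq\beta X$, consider the following conditions.
\begin{itemize}
\item[(1)] $X$ has no expanders away from $U$.
\item[(2)] $K_*(\cJ^\circ)\to K_*(\cJ)$ is an isomorphism for every closed ideal $\cJ$ of $C^*(X)$ that contains $\cI(X,U)$.
\item[(3)] $K_*(\cI(X,U'))\to K_*(\cG(X,U'))$ is an isomorphism for every invariant open set $U'\supseteq U$.
\end{itemize}
Then \textup{(1)}$\Rightarrow$\textup{(2)}$\Rightarrow$\textup{(3)}. The three conditions are equivalent if $U$ is $\sigma$-compact, in particular if $U=\bigcup_R\overline{B(Y,R)}$ for a non-empty subspace $Y$.
\end{Cor}

\begin{proof}
If $Y$ is $U$-small and $\cJ\supseteq\cI(X,U)$, then $\chi_Y\cJ\subseteq\cI(X,U)\subseteq\cJ^\circ$. So Theorem \ref{thm:main} gives (1)$\Rightarrow$(2). The implication (2)$\Rightarrow$(3) is immediate, and Proposition \ref{pro:trace} gives the converse.
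\end{proof}

\subsection{Crossed products by the coarse groupoid}

Recall from \cite{STY} that $G(X)$ is the union of the closures in $\beta(X\times X)$ of the sets $\Delta_R=\{(x,y):d(x,y)\le R\}$. Its unit space is $\beta X$. For a $G(X)$-$C^*$-algebra $\cB$, the maximal crossed product is the enveloping $C^*$-algebra of the convolution algebra of compactly supported sections. It contains $\cB$ as the sections supported on the unit space.

\begin{Cor}\label{cor:crossed}
Suppose that $X$ contains no expanders, and let $\cB$ be a $G(X)$-$C^*$-algebra. Every surjective $*$-homomorphism from $\cB\rtimes_{\max}G(X)$ that is injective on $\cB$ induces an isomorphism in $K$-theory. In particular, this holds for the quotient map onto $\cB\rtimes_rG(X)$.
\end{Cor}

\begin{proof}
The algebra $\ell^\infty(X)=C(\beta X)$ acts by multipliers on $\cA=\cB\rtimes_{\max}G(X)$. If a section $f$ is supported in $\overline{\Delta_R}$, then $\chi_Yf\chi_Z$ is supported in the closure of $\Delta_R\cap(Y\times Z)$. Hence $f\in\cA_R$, and $\cA$ is a $C^*$-algebra over $X$. Let $\Theta$ be the map of Lemma \ref{lem:blocks} for the partition of $X$ into points. The same support statement shows that $\Theta(f)\in\cB$, and so $\Theta(\cA)\subseteq\cB$.

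Let $\cJ$ be the kernel of the given $*$-homomorphism, and let $T\in\cJ\cap\cA_R$. Write $T=\sum T_{ij}$ as in the proof of Lemma \ref{lem:commutator}, with $X'=X$. By \eqref{eq:normaliser}, $T_{ij}^*T_{ij}$ commutes with every $\chi_Z$. Therefore
\[
T_{ij}^*T_{ij}=\Theta(T_{ij}^*T_{ij})\in\cB\cap\cJ=\{0\}.
\]
Thus $\cJ^\circ=0$, and Theorem \ref{thm:main} gives $K_*(\cJ)=0$. The six-term sequence completes the proof.
\end{proof}

\begin{thebibliography}{WXYZ24}

\bibitem[AT15]{AT} G.~Arzhantseva and R.~Tessera, \emph{Relative expanders}, Geom. Funct. Anal. \textbf{25} (2015), 317--341.

\bibitem[ABS64]{ABS} M.~F.~Atiyah, R.~Bott and A.~Shapiro, \emph{Clifford modules}, Topology \textbf{3} (1964), suppl.~1, 3--38.

\bibitem[BGL+26]{BGL} B.~M.~Braga, C.~Gartland, G.~Lancien, P.~Motakis, E.~Perneck\'a and Th.~Schlumprecht, \emph{Expanders prevent Property (H)}, arXiv:2609.22416.

\bibitem[CW04]{CW} X.~Chen and Q.~Wang, \emph{Ideal structure of uniform Roe algebras of coarse spaces}, J. Funct. Anal. \textbf{216} (2004), 191--211.

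\bibitem[CWZ26]{CWZ} Q.~Cheng, Y.~Wang and Y.~Zhang, \emph{Uniform embeddings of Banach space spheres into Hilbert spaces and Property (H)}, arXiv:2610.06543.

\bibitem[CE76]{CE} M.-D.~Choi and E.~G.~Effros, \emph{The completely positive lifting problem for $C^*$-algebras}, Ann. of Math. (2) \textbf{104} (1976), 585--609.

\bibitem[Day57]{Day} M.~M.~Day, \emph{Amenable semigroups}, Illinois J. Math. \textbf{1} (1957), 509--544.

\bibitem[FS14]{FS} M.~Finn-Sell, \emph{Fibred coarse embeddings, a-T-menability and the coarse analogue of the Novikov conjecture}, J. Funct. Anal. \textbf{267} (2014), 3758--3782.

\bibitem[GLW25]{GLW} L.~Guo, K.~Li and Q.~Wang, \emph{$K$-theory of ghostly ideals for $\ell^p$-coarsely embeddable spaces}, arXiv:2511.22438.

\bibitem[HLS02]{HLS} N.~Higson, V.~Lafforgue and G.~Skandalis, \emph{Counterexamples to the Baum--Connes conjecture}, Geom. Funct. Anal. \textbf{12} (2002), 330--354.

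\bibitem[Hum17]{Hume} D.~Hume, \emph{A continuum of expanders}, Fund. Math. \textbf{238} (2017), 143--152.

\bibitem[KY12]{KY} G.~Kasparov and G.~Yu, \emph{The Novikov conjecture and geometry of Banach spaces}, Geom. Topol. \textbf{16} (2012), 1859--1880.

\bibitem[KKM29]{KKM} B.~Knaster, C.~Kuratowski and S.~Mazurkiewicz, \emph{Ein Beweis des Fixpunktsatzes f\"ur $n$-dimensionale Simplexe}, Fund. Math. \textbf{14} (1929), 132--137.

\bibitem[Kun16]{Kun} G.~Kun, \emph{On sofic approximations of Property (T) groups}, arXiv:1606.04471.

\bibitem[LSZ20]{LSZ} K.~Li, J.~\v Spakula and J.~Zhang, \emph{Measured asymptotic expanders and rigidity for Roe algebras}, arXiv:2010.10749.

\bibitem[Mad92]{Mad} J.~Madore, \emph{The fuzzy sphere}, Classical Quantum Gravity \textbf{9} (1992), 69--87.

\bibitem[Mat97]{Mat} J.~Matou\v sek, \emph{On embedding expanders into $\ell_p$ spaces}, Israel J. Math. \textbf{102} (1997), 189--197.

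\bibitem[RW14]{RW} J.~Roe and R.~Willett, \emph{Ghostbusting and property A}, J. Funct. Anal. \textbf{266} (2014), 1674--1684.

\bibitem[STY02]{STY} G.~Skandalis, J.-L.~Tu and G.~Yu, \emph{The coarse Baum--Connes conjecture and groupoids}, Topology \textbf{41} (2002), 807--834.

\bibitem[Spe50]{Spe} E.~Specker, \emph{Additive Gruppen von Folgen ganzer Zahlen}, Portugal. Math. \textbf{9} (1950), 131--140.

\bibitem[Tes09]{Tes} R.~Tessera, \emph{Coarse embeddings into a Hilbert space, Haagerup property and Poincar\'e inequalities}, J. Topol. Anal. \textbf{1} (2009), 87--100.

\bibitem[Tu99]{Tu} J.-L.~Tu, \emph{La conjecture de Baum--Connes pour les feuilletages moyennables}, $K$-Theory \textbf{17} (1999), 215--264.

\bibitem[WXYZ24]{WXYZ} J.~Wang, Z.~Xie, G.~Yu and B.~Zhu, \emph{$\ell^p$-coarse Baum--Connes conjecture for $\ell^q$-coarse embeddable spaces}, arXiv:2411.15070.

\bibitem[WZ23]{WZ} Q.~Wang and J.~Zhang, \emph{Ghostly ideals in uniform Roe algebras}, arXiv:2301.04921.

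\bibitem[WFZ25]{WFZ} Z.~Wang, B.~Fu and J.~Zhang, \emph{Fibring structures of ideals in Roe algebras and their $K$-theories}, arXiv:2507.17105.

\bibitem[WY20]{WY} R.~Willett and G.~Yu, \emph{Higher index theory}, Cambridge Studies in Advanced Mathematics, vol.~189, Cambridge University Press, 2020.

\end{thebibliography}

\end{document}
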